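\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}

\title{On Linear Time Johnson-Lindenstrauss Embeddings via Coded Modewise Compression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\gamma\in(0,1)$ be fixed and let $m\le N^{1-\gamma}$. We prove that any $m$ Walsh-Hadamard coefficients of a vector in $\R^N$ can be computed exactly with $\cO(N)$ arithmetic operations, where the classical pruned transform takes $\cO(N\log m)$. As a consequence we obtain Johnson-Lindenstrauss transforms which have both the optimal number of rows, $m=\cO(\epsilon^{-2}\log(2/p))$, and an $\cO(N)$-time matrix-vector multiply throughout this range. This settles the complexity of Johnson-Lindenstrauss transforms whenever the dimension is reduced by a polynomial factor. It also gives linear time subspace embeddings and restricted isometries with as few rows as Gaussian matrices, up to constants. The algorithm reshapes its input into tensors, applies an erasure code across them, and compresses each coded tensor along only a constant number of its modes.
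\end{abstract}

\textbf{Keywords} Johnson-Lindenstrauss lemma, Walsh-Hadamard transform, Modewise maps, Matrix rigidity

\textbf{Mathematics Subject Classification} 68W20, 65T50, 68Q25

\section{Introduction}

Fix $\epsilon,p\in(0,1)$. This paper concerns the cost of multiplying by a random matrix $\Phi\in\R^{m\times N}$ for which
\[
\mathbb{P}\Big[\,\big|\|\Phi x\|_2^2-\|x\|_2^2\big|>\epsilon\|x\|_2^2\,\Big]\le p \tag{$\dagger$}
\]
holds for each fixed $x\in\R^N$. We call such a matrix an {\bf $(\epsilon,p)$-JL transform}, after Johnson and Lindenstrauss \cite{JL}. The number of rows required is of order $\min\{N,\epsilon^{-2}\ln(1/p)\}$ for small $\epsilon$ and $p$ \cite{JW,KMN}, and Gaussian matrices attain it at a cost of order $mN$ per vector. Ailon and Chazelle \cite{AC} began the study of faster transforms. Ailon and Liberty \cite{AL09} then reached $\cO(N\log m)$ time for $m\le N^{1/2-\gamma}$. Later work has widened the range of $m$, reduced the memory used, or treated infinite sets \cite{AL13,KW,BK,JPSSS,IST,Chi}. All of these running times contain a term $N\log m$ or $N\log N$, and $\cO(N\log m)$ is still the bound used in current applications \cite{FW}.\\

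{\bf The Linear Time Question:} Can the logarithm be removed, so that a JL transform costs no more than reading its input? Liberty, Ailon, and Singer \cite{LAS} achieved $\cO(N)$ time for vectors which are already well spread. For arbitrary vectors, the mailman algorithm \cite{LZ} gives linear time when $m=\cO(\log N)$, while the sparse matrices of \cite{KN} spend order $\epsilon^{-1}\ln(1/p)$ operations per coordinate. In the opposite direction, Ailon and Liberty \cite{AL09} raised the problem of proving a superlinear lower bound when $m=N^{\Omega(1)}$. {\it We show that linear time is possible for all $m\le N^{1-\gamma}$, with no loss in the number of rows.}\\

{\bf Modewise Compression with Blocks of Constant Size:} Our algorithm resembles a construction of Iwen, Schmidt, and Tavakoli \cite{IST}. They reshape a vector into a tensor and compress one mode with a small matrix, so that an expensive second stage sees only a short vector. Each of their blocks has to be embedded faithfully on its own. This forces blocks of length at least $m^2$ and leads to a cost of order $\log m$ per coordinate, whose necessity they do not address. We also compress along single modes, but use blocks of {\it constant} length. Compressing such blocks destroys information. An erasure code lets us recover the part of it which is needed.

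\subsection{The Proposed Construction and A Motivating Example}

Let $H_N$ be the $N\times N$ Walsh-Hadamard matrix with entries $\pm1$, where $N$ is a power of two. Our transform is
\begin{equation}\label{eq:Phi}
\Phi:=W_3\,D_2\,\Pi\,\Big(\sqrt{m_1/m_2}\;W_2^{\top}\Big)\,W_1D_1 .
\end{equation}
Here $W_1\in\R^{m_1\times N}$, $W_2\in\R^{m_1\times m_2}$, and $W_3\in\R^{m\times m_2}$ are fixed, rescaled row submatrices of Walsh-Hadamard matrices. The matrices $D_1,D_2$ are diagonal with random signs, and $\Pi$ is a random permutation matrix. Both $m_1$ and $m_2$ exceed $m$ only by polylogarithmic factors. The entire difficulty is therefore to apply $W_1$ in linear time.

The following example shows where the savings come from. Suppose that $x_1,\dots,x_w$ are tensors with $2w$ modes, and that for every set $J$ of $w$ modes we want the marginals obtained by summing each $x_i$ over the modes in $J$. One could begin by summing each $x_i$ along single modes. At least $w+1$ first modes are needed if every $J$ is to contain one, so this takes $w+1$ passes over the data.

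Instead, form linear combinations $u_1,\dots,u_{2w}$ of the $x_i$, any $w$ of which determine them all, and sum $u_\mu$ along mode $\mu$ only. These sums amount to two passes over the data. Given $J$, the $J$-marginal of $u_\mu$ can be computed from this smaller data for each of the $w$ indices $\mu\in J$. By linearity, these determine the $J$-marginals of all the $x_i$.

\subsection{Main Results and Discussion}

Running times count exact arithmetic operations, as defined in Section~\ref{sec:prelim}. We begin with a deterministic result.

\begin{theorem}[Subsampled Hadamard Matrices in Linear Time]\label{thm:rows}
For every $\gamma\in(0,1)$ there is a constant $C_\gamma$ such that any matrix consisting of at most $N^{1-\gamma}$ rows of $H_N$ can be applied with at most $C_\gamma N$ operations.
\end{theorem}

\begin{proof}
Write $H_N=QP$ as in Theorem~\ref{thm:factor}. Compute $Px$, and then evaluate only the required rows of $Q$.
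\end{proof}

Theorem~\ref{thm:rows} replaces the $\cO(N\log m)$ bound for the pruned transform in \cite{AL09}. It speeds up existing matrices without changing them. For example, the subsampled Hadamard matrices with random signs which embed manifolds in \cite[Theorem 1.2]{IST} can be applied in $\cO(N)$ time whenever they have at most $N^{1-\gamma}$ rows. The fastest bound highlighted in \cite{IST} is $\cO(N\log\log N)$, for manifolds of polylogarithmic dimension. Our main result also attains the optimal number of rows.

\begin{theorem}[Optimal JL Transforms in Linear Time]\label{thm:main}
There is an absolute constant $C$, and for every $\gamma\in(0,1)$ a constant $C_\gamma$, with the following property. If $\epsilon,p\in(0,1)$ and the integers $m,N$ satisfy
\[
C\epsilon^{-2}\ln(2/p)\le m\le N^{1-\gamma},
\]
then there is an $(\epsilon,p)$-JL transform $\Phi\in\R^{m\times N}$, every realization of which can be applied with at most $C_\gamma N$ operations.
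\end{theorem}

\begin{proof}
For $N$ bounded in terms of $\gamma$, use a Gaussian matrix. Otherwise, pad with zeros so that $N$ is a power of two and apply Theorem~\ref{thm:JL}, where $m_1\le m_2\le N^{1-\gamma/2}$. Theorem~\ref{thm:rows} with $\gamma/2$ handles $W_1$. The usual fast transform applies $W_2^\top$ and $W_3$ with $\cO(m_2\log m_2)=\cO(N)$ operations.
\end{proof}

This running time is optimal. If $p\le1/2$, then $(\dagger)$ applied to the coordinate vectors shows that some realization has at least $N/2$ nonzero columns. Merging these inputs into $m$ outputs takes at least $N/2-m$ operations.

\begin{corollary}[Finite Sets, Subspaces, and Sparse Vectors]\label{cor:sets}
Let $m\le N^{1-\gamma}$ and $m\ge C'\epsilon^{-2}(K+\ln(2/p))$, where $C'$ is an absolute constant and $K\ge0$. There is a random $m\times N$ matrix, applicable with $\cO_\gamma(N)$ operations, which with probability at least $1-p$ preserves squared norms within a factor $1\pm\epsilon$ on any one of the following sets:
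\begin{enumerate}
\item the differences of a fixed finite set $X$ with $\ln|X|\le K$;
\item a fixed subspace of dimension $d\le K$;
\item all $s$-sparse vectors, where $s\ln(eN/s)\le K$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with accuracy $\epsilon/2$ and take a union bound. For the second case, the unit sphere of the subspace has a $1/4$-net of size at most $9^d$, and the norm of a quadratic form is at most twice its largest absolute value on such a net. For the third, use these nets in all $\binom Ns\le(eN/s)^s$ coordinate subspaces.
\end{proof}

By comparison, the restricted isometries of Ailon and Rauhut \cite{AR} take $\cO(N\log N)$ time and require $s$ to be below roughly $\sqrt N$.

Our results have three limitations. They do not cover $m=N^{1-o(1)}$, and in particular do not speed up the full transform. The constants $C_\gamma$ are far too large for practical use. Finally, we do not analyze floating point stability, although Remark~\ref{rem:bits} shows that Theorem~\ref{thm:rows} does not rely on long numbers.

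\subsection{Paper Outline and Comments on Proof Elements}

Section~\ref{sec:prelim} collects known tools, two of which drive the algorithm. The first is the discovery of Alman and Williams \cite{AW} that Walsh-Hadamard matrices are sums of a sparse matrix and a low-rank matrix. The second is Spielman's family of linear time encodable codes \cite{Spi}.

Section~\ref{sec:fast} contains the new argument. It shows that all the linear forms needed by the low-rank part can be evaluated in linear time. Encoding data before applying a linear map, and decoding afterwards, is familiar from fault tolerant and coded computation \cite{HA,Lee}. Here the code is used to save work, and its erasures are the coded tensors which were compressed along the wrong modes.

Alman and Rao \cite{ARao} previously used non-rigidity to improve the leading constant of the full transform. We also recall a recent announcement \cite{OAI} of an exact Fourier transform with $\cO(N(\log N)^{1-c})$ operations for a very small $c>0$, which likewise mixes several arrays linearly. We use neither result.

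Section~\ref{sec:JL} proves $(\dagger)$ for the matrix \eqref{eq:Phi}. Polylogarithmic overheads are harmless at that stage, so standard concentration inequalities suffice.

\section{Definitions, Notation, and Preliminaries}\label{sec:prelim}

An {\bf operation} computes $ay+bz$, where $y,z$ are inputs or earlier results and $a,b$ are constants independent of the input. We write $[n]=\{1,\dots,n\}$, and denote the operator and Frobenius norms by $\|\cdot\|$ and $\|\cdot\|_F$. For $q=2^a$ the entries of $H_q$ are $(-1)^{|u\cap v|}$, where $u,v\subseteq[a]$. Thus $H_{qq'}=H_q\otimes H_{q'}$.

A {\bf tensor with $n$ modes} is an element $x\in(\R^q)^{\otimes n}$. For $F\in\R^{r\times q}$ and $J\subseteq[n]$, the {\bf contraction} $F_Jx$ is obtained by applying $F$ along each mode in $J$, in any order. It has $(r/q)^{|J|}q^n$ entries, and we call $|J|$ its {\bf order}. Computing $F_{\{\mu\}}x$ takes at most $rq^n$ operations. Up to a reordering of coordinates, $F_{\{\mu\}}$ is a block diagonal map of the kind used in \cite{IST}.

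\subsection{Non-Rigidity and Erasure Codes}

We need the theorem of Alman and Williams only for matrices of constant size. A short proof of this form is included.

\begin{lemma}[See \cite{AW}]\label{lem:AW}
Let $\eta,\delta\in(0,1)$. For every sufficiently large power of two $q$ there are integer matrices $S$, $E$, $F$ such that $H_q=S+EF$, the matrix $F$ has $r\le\delta q$ rows, and each row of $S$ has at most $q^\eta$ nonzero entries.
\end{lemma}

\begin{proof}
Let $q=2^a$, and choose $\kappa\in(0,1/8)$ so that the binary entropy of $4\kappa$ is at most $\eta$. In the identity
\[
(-1)^{|u\cap v|}=\sum_{t\subseteq[a]}(-2)^{|t|}\,\mathbf 1[t\subseteq u]\,\mathbf 1[t\subseteq v]
\]
each $t$ contributes a matrix of rank one. Let $L$ be the sum of the terms with $|t|\le(1/2-\kappa)a$. By Hoeffding's inequality there are at most $e^{-2\kappa^2a}q$ of them. The $(u,v)$ entry of $H_q-L$ vanishes unless $|u\cap v|>(1/2-\kappa)a$.

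Obtain $S$ from $H_q-L$ by zeroing all rows and columns indexed by sets of size greater than $(1/2+\kappa)a$. Then $H_q-S$ is a sum of at most $3e^{-2\kappa^2a}q$ outer products of integer vectors, and this number is at most $\delta q$ for large $a$. If $S_{u,v}\ne0$, then $|u\triangle v|=|u|+|v|-2|u\cap v|<4\kappa a$. For each $u$ at most $2^{\eta a}$ sets $v$ satisfy this.
\end{proof}

\begin{lemma}[Spielman's Codes over the Rationals]\label{lem:code}
There are absolute constants $c\in\mathbb N$ and $\beta>0$ such that for every $T$ there is a matrix $G\in\mathbb Z^{cT\times T}$ with the following properties. It can be applied with $\cO(T)$ additions in depth $\cO(\log 2T)$, and it retains rank $T$ when fewer than $\beta cT$ of its rows are deleted.
\end{lemma}

\begin{proof}
Spielman \cite{Spi} constructs binary linear codes of constant rate and constant relative distance which are encoded by parity circuits of linear size and logarithmic depth. Padding with zeros gives such a code for every message length $T$, with block length $cT$ and distance at least $\beta cT$. Replace each parity gate by an integer addition. The resulting matrix $G$ reduces modulo $2$ to the generator matrix. After the deletions some $T\times T$ minor is therefore odd, and so nonzero.
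\end{proof}

\subsection{Subsampled Hadamard Matrices and Concentration}

The {\bf restricted isometry constant} $\Delta_s(A)$ is the supremum of $|\|Ax\|_2^2-1|$ over $s$-sparse unit vectors $x$. We use the following published results.

\begin{enumerate}
\item[(F1)] (\cite{RV08}; \cite[Theorem 12.31]{FR}.) There is an absolute constant $C_0\ge1$ such that, if $\theta\in(0,1)$ and $m\ge C_0\theta^{-2}s\ln^4d$, then $m$ independent uniform rows of $H_d$, scaled by $m^{-1/2}$, satisfy $\Delta_s\le\theta$ with probability at least $1-d^{-\ln^3d}$.
\item[(F2)] (\cite[Proposition 6.6]{FR}.) If $s\ge s_0$, then $\Delta_s\le(s/s_0)\Delta_{2s_0}$.
\item[(F3)] (\cite[Theorem 4]{Hoe}; \cite{GN}.) The expectation of a convex function of a sum of sampled matrices is no larger for sampling without replacement than with replacement.
\item[(F4)] (\cite{KW}; \cite[Theorem 9.36]{FR}.) Let $k\ge32\ln(4/p)$ be even, let $\Delta_k(A)\le\theta$ with $0<\theta<1/4$, and let $D$ be diagonal with independent random signs. For each $x$, $|\|ADx\|_2^2-\|x\|_2^2|\le4\theta\|x\|_2^2$ with probability at least $1-p$.
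\item[(F5)] (Hanson-Wright \cite{RV13}.) For a vector $\sigma$ of independent random signs and a square matrix $M$, $|\sigma^\top M\sigma-\operatorname{tr}M|\le C_1(\sqrt k\|M\|_F+k\|M\|)$ with probability at least $1-2e^{-k}$, where $C_1$ is absolute.
\item[(F6)] (Negative association \cite{JP}.) For nonnegative $a_j,b_j$ and a uniform permutation $\pi$, $\E\exp(\sum_ja_jb_{\pi(j)})\le\prod_j\E\exp(a_jb_{\pi(j)})$.
\end{enumerate}

Fact (F4) holds for every $\theta>0$. Indeed, stacking $\sqrt\alpha A$ on top of $\sqrt{1-\alpha}\,I$ multiplies $A^\top A-I$ by $\alpha$, and $\alpha$ may be taken as small as we like.

\begin{lemma}[Good Row Sets]\label{lem:rowsets}
Let $\Lambda:=49C_0\ln^4N$. Suppose that $1\le k\le m\le d\le N$, where $d\ge4$ is a power of two. Then there are $m$ distinct rows of $H_d$ which, scaled by $m^{-1/2}$, form a matrix $W$ such that
\begin{enumerate}
\item[(a)] $W$ has unit columns and $WW^\top=(d/m)I$;
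\item[(b)] $\Delta_k(W)\le\Lambda\sqrt{k/m}$;
\item[(c)] for every unit vector $\xi$, the squares of any $m$ entries of $W^\top\xi$ sum to at most $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda=C_0\ln^4d$, and first sample rows with replacement. We claim that $\E\Delta_s\le16\lambda\sqrt{s/m}$ for all $s\le m$. Since the columns are unit vectors, $\Delta_s\le s$ always. This proves the claim if $m<4\lambda$. If $s\lambda<m$, then (F1) with $\theta=\sqrt{s\lambda/m}$ gives $\E\Delta_s\le\theta+sd^{-\ln^3d}\le2\theta$. In the remaining case, this bound and (F2) with $s_0=\lfloor m/(4\lambda)\rfloor$ give $\E\Delta_s\le2s/s_0\le16\lambda s/m$.

By (F3) the claim also holds for distinct rows. Markov's inequality then gives one choice of rows with $\Delta_s\le48\lambda\sqrt{s/m}$ for both $s=k$ and $s=m$. This proves (b). It also shows that any $m$ columns have squared operator norm at most $1+48\lambda\le\Lambda$, which is (c). Property (a) holds for any distinct rows.
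\end{proof}

\section{New Fast Algorithms for Subsampled Hadamard Matrices}\label{sec:fast}

We proceed in two steps. First we compute all contractions of a suitable order in linear time. We then show that each Walsh-Hadamard coefficient can be read off cheaply from the input and these contractions.

\subsection{The Case of High Order Contractions}

Given $\eta\in(0,1/2)$, and with $c,\beta$ as in Lemma~\ref{lem:code}, fix a positive integer $b$ and numbers $\theta,\delta$ by
\begin{equation}\label{eq:constants}
2(1-\eta)^b<\beta,\qquad \theta:=4^{-1/\eta},\qquad \delta:=\frac{\theta}{cb}.
\end{equation}
These depend on $\eta$ alone. In particular, they do not depend on $q$.

\begin{theorem}[All Contractions in Linear Time]\label{thm:contract}
Let $F\in\R^{r\times q}$ with $r\le\delta q$. Put $\ell=\lceil\eta n\rceil$ and $w=2\ell$, and suppose that $w\le n$ and $n^b\le T\le2^n$. Given $T$ tensors with $n$ modes, all of their contractions of order $w$ can be computed with $\cO_{\eta,q}(N)$ operations, where $N:=Tq^n$.
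\end{theorem}

\begin{proof}
The algorithm has levels $j=0,\dots,\ell$. Level $j$ holds $T(cbr)^j$ tensors with $n-j$ modes, and its task is to find all of their contractions of order $w-j$. Level $0$ holds the input. The number of entries held at level $j$ is
\begin{equation}\label{eq:size}
N_j:=T(cbr)^jq^{n-j}\le\theta^jN .
\end{equation}
We will also use that $r/q\le\theta\le1/4$ and $\theta^\ell\le4^{-n}$.\\

\textbf{Step 1: Passing from level $j$ to level $j+1$.} Divide the tensors into batches of size $T$. For a batch $x_1,\dots,x_T$, apply the matrix $G$ of Lemma~\ref{lem:code} entrywise to form
\[
u_g:=\sum_{i=1}^TG_{g,i}\,x_i,\qquad g\in[cT].
\]
Assign a tuple in $[n-j]^b$ to each $g$ by cycling through all such tuples. Since $(n-j)^b\le cT$, each tuple is used at most $2cT/(n-j)^b$ times.

For each $g$, and each of the $b$ entries $\mu$ of its tuple, compute $F_{\{\mu\}}u_g$. Slice the result along mode $\mu$ into $r$ tensors with $n-j-1$ modes. These slices, counted with repetitions, are the tensors of level $j+1$. This step takes $\cO(cbrN_j)$ operations. By \eqref{eq:size}, its total cost over all levels is $\cO_{\eta,q}(N)$.\\

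\textbf{Step 2: Solving level $\ell$.} Compute each required contraction directly, one mode at a time. The data shrinks by a factor $r/q\le1/4$ with each mode, so one set of modes costs at most $2rN_\ell$ operations over all the tensors. There are at most $2^n$ sets. The total is at most $2r\,2^n\theta^\ell N\le2r\,2^{-n}N$.\\

\textbf{Step 3: Solving level $j$ from level $j+1$.} Fix a batch at level $j<\ell$ and a set $J\subseteq[n-j]$ with $|J|=w-j$. Call $g$ {\it available} if its tuple contains some $\mu\in J$. In that case
\[
F_Ju_g=F_{J\setminus\{\mu\}}\big(F_{\{\mu\}}u_g\big).
\]
The right side consists of contractions of order $w-j-1$ of the $r$ slices of $F_{\{\mu\}}u_g$. Hence $F_Ju_g$ has already been computed at level $j+1$.

Since $|J|\ge\eta n$, at most a fraction $(1-\eta)^b$ of all tuples avoid $J$. The number of unavailable $g$ is therefore at most $2cT(1-\eta)^b<\beta cT$. By Lemma~\ref{lem:code}, some $T$ available rows of $G$ form an invertible matrix. Because
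\[
F_Ju_g=\sum_{i=1}^TG_{g,i}\,F_Jx_i ,
\]
applying the inverse of that matrix entrywise recovers $F_Jx_1,\dots,F_Jx_T$. The inverse does not depend on the input, so this takes at most $T$ operations per recovered entry.

The number of entries recovered at level $j$ is at most
\[
2^n(r/q)^{w-j}N_j\le2^n\theta^wN\le8^{-n}N.
\]
As $T\le2^n$, the total cost of this step over all levels is at most $n4^{-n}N$.
\end{proof}

\subsection{A Factorization of the Walsh-Hadamard Matrix}

\begin{theorem}[Linear Time Preprocessing for All Coefficients]\label{thm:factor}
Let $\gamma\in(0,1)$. For every power of two $N$ there is a factorization $H_N=QP$ in which $P$ can be applied with $\cO_\gamma(N)$ operations and each row of $Q$ has at most $N^\gamma$ nonzero entries.
\end{theorem}

\begin{proof}
Set $\eta=\gamma/6$ and take $b,\theta,\delta$ from \eqref{eq:constants}. Then use Lemma~\ref{lem:AW} to fix $q\ge2^{1/\eta}$ and $H_q=S+EF$. We may assume that $N$ is large in terms of $\gamma$, since otherwise $P=H_N$ and $Q=I$ will do.

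Let $n$ be the largest integer with $n^bq^n\le N$, and put $T=N/q^n$. Then $T$ is a power of two and $n^b\le T<q(n+1)^b$. For large $N$ we have $T\le2^n$ and $w:=2\lceil\eta n\rceil\le n$. Reshape the input $x$ into $T$ tensors $x_1,\dots,x_T$ with $n$ modes, so that $H_N=H_T\otimes H_q^{\otimes n}$. Expanding the tensor power gives
\[
H_q^{\otimes n}=\sum_{I\subseteq[n]}M_I ,
\]
where $M_I$ applies $EF$ along the modes in $I$ and $S$ along the others.

If $|I|<w$, then each entry of $M_Ix_i$ is a linear combination of at most $q^{w+\eta n}$ entries of $x_i$.

If $|I|\ge w$, let $J$ consist of the first $w$ elements of $I$. Then $M_I=E_JK_IF_J$, where $E_J$ applies $E$ along $J$, and $K_I$ applies the factors of $M_I$ along the modes outside $J$. Define
\[
y_{I,i}:=K_IF_Jx_i .
\]
Each entry of $M_Ix_i=E_Jy_{I,i}$ is a linear combination of at most $r^w\le q^w$ entries of $y_{I,i}$.

Let $Px$ list $x$ together with all the $y_{I,i}$. Theorem~\ref{thm:contract} provides all the $F_Jx_i$ with $\cO_\gamma(N)$ operations. The $y_{I,i}$ have at most $2^n\theta^wN\le8^{-n}N$ entries in total, and applying $K_I$ one mode at a time costs at most $nq$ operations per entry. Thus $P$ costs $\cO_\gamma(N)$.

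Finally, each entry of $H_Nx$ is a signed sum of one entry from each $M_Ix_i$. It is therefore a linear combination of at most
\[
T\,2^nq^{w+\eta n}\le4^nq^{3\eta n+2}\le q^{5\eta n+2}\le q^2N^{5\gamma/6}\le N^\gamma
\]
entries of $Px$. These combinations are the rows of $Q$.
\end{proof}

\begin{remark}\label{rem:bits}
Suppose that the input consists of integers with $\cO(\log N)$ bits. Step 1 uses only additions and the fixed integer matrix $F$. By the depth bound in Lemma~\ref{lem:code}, each level adds $\cO(\log\log N)$ bits, while the amount of data decreases geometrically. If Theorem~\ref{thm:factor} is applied with $\gamma/2$, then all the other steps needed for Theorem~\ref{thm:rows} take $N^{1-\Omega_\gamma(1)}$ operations on rationals of polylogarithmic length. The count in Theorem~\ref{thm:rows} therefore remains $\cO_\gamma(N)$ when arithmetic is performed on words of $\cO(\log N)$ bits.
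\end{remark}

\section{Reaching the Optimal Embedding Dimension}\label{sec:JL}

We now specify the matrix \eqref{eq:Phi}. Let $N\ge4$ be a power of two, let $\Lambda$ be as in Lemma~\ref{lem:rowsets}, and set $k=2\lceil16\ln(40/p)\rceil$. Suppose that $k\le m$ and $4\Lambda^5m\le N$. Choose powers of two
\[
m_1\in[\Lambda^2m,\,2\Lambda^2m),\qquad m_2\in[\Lambda^3m_1,\,2\Lambda^3m_1),
\]
and take $W_1,W_2,W_3$ from Lemma~\ref{lem:rowsets} with this value of $k$. The matrices $D_1,D_2,\Pi$ are uniform and independent. By property (a), $V:=\sqrt{m_1/m_2}\,W_2^\top$ is an isometry. The first lemma shows that its range consists of nearly flat vectors.

\begin{lemma}\label{lem:flat}
Every unit vector $y$ in the range of $V$ can be written as $y=u+v$, with disjoint supports, where $\|u\|_2\le1/\Lambda$ and $\|v\|_\infty^2\le\Lambda/m_2$.
\end{lemma}

\begin{proof}
Let $u$ keep the $m_1$ entries of $y$ which are largest in magnitude. Property (c) for $W_2$ gives $\|u\|_2^2\le\Lambda m_1/m_2\le\Lambda^{-2}$. Also, $\|v\|_\infty^2\le\|u\|_2^2/m_1\le\Lambda/m_2$.
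\end{proof}

On the flat part, the random permutation removes all logarithmic losses.

\begin{lemma}\label{lem:perm}
Suppose that $\|v\|_2\le1$ and $\|v\|_\infty^2\le\Lambda/m_2$. Then $B:=W_3\operatorname{diag}(\Pi v)$ satisfies $\|B\|^2\le16/m$ with probability at least $1-e^{-m}$.
\end{lemma}

\begin{proof}
Fix a unit vector $\xi\in\R^m$ and put $a_j=(W_3^\top\xi)_j^2$. Then $\|B^\top\xi\|_2^2=\sum_ja_jv_{\pi(j)}^2$ for a uniform permutation $\pi$. By (a), $\sum_ja_j=m_2/m$. By (c), the $m$ largest $a_j$ sum to at most $\Lambda$, so the others are each at most $\Lambda/m$. The terms with the $m$ largest $a_j$ contribute at most $\Lambda^2/m_2\le1/m$.

Let $Z$ be the sum of the other terms. Each lies in $[0,h]$, where $h:=\Lambda^2/(mm_2)$, and $\E Z\le1/m$. Fact (F6) and the bound $e^t\le1+2t$ on $[0,1]$ give $\E e^{Z/h}\le e^{2/(mh)}$. Hence
\[
\mathbb P[Z\ge3/m]\le e^{-1/(mh)}=e^{-m_2/\Lambda^2}\le e^{-3m}.
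\]
Take a union bound over a $1/2$-net of the unit sphere with at most $5^m$ points. With probability at least $1-e^{-m}$ we have $\|B^\top\xi\|_2^2\le4/m$ on the net, and then $\|B\|^2\le16/m$.
\end{proof}

\begin{theorem}[The Proposed Matrices are JL Transforms]\label{thm:JL}
There is an absolute constant $C$ such that the matrix \eqref{eq:Phi} satisfies $(\dagger)$ whenever $m\ge C\epsilon^{-2}\ln(2/p)$ and $4\Lambda^5m\le N$.
\end{theorem}

\begin{proof}
Put $\tau=\sqrt{k/m}$. By taking $C$ large we may make $\tau$ any small constant multiple of $\epsilon$. Our choice of $k$ makes each use of (F4) fail with probability at most $p/10$.

Let $x$ be a unit vector and $z=W_1D_1x$. Since $\Delta_k(W_1)\le\Lambda\sqrt{k/m_1}\le\tau$, fact (F4) gives $|\|z\|_2^2-1|\le4\tau$. Condition on a $D_1$ for which this holds, and split $y=Vz/\|z\|_2$ as $u+v$ by Lemma~\ref{lem:flat}. With $\Psi=W_3D_2\Pi$, define the symmetric bilinear form
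\[
\mathcal E(f,g):=\langle\Psi f,\Psi g\rangle-\langle f,g\rangle .
\]
Then
\begin{equation}\label{eq:split}
\|\Phi x\|_2^2=\|z\|_2^2\,\big(1+\mathcal E(u,u+2v)+\mathcal E(v,v)\big).
\end{equation}

For fixed unit vectors $f,g$, condition on $\Pi$ and apply (F4) to $\Pi(f+g)$ and $\Pi(f-g)$. Since $\Delta_k(W_3)\le\Lambda\tau$, polarization gives $|\mathcal E(f,g)|\le4\Lambda\tau$ with probability at least $1-p/5$. Rescaling, and using $\|u\|_2\le1/\Lambda$ and $\|u+2v\|_2\le2$, we obtain
\[
|\mathcal E(u,u+2v)|\le8\tau .
\]

Next, $\Psi v=B\sigma$, where $B$ is as in Lemma~\ref{lem:perm} and $\sigma$ is the diagonal of $D_2$. Put $M=B^\top B$. The columns of $W_3$ are unit vectors, so $\operatorname{tr}M=\|v\|_2^2\le1$. On the event of Lemma~\ref{lem:perm} we have $\|M\|\le16/m$ and $\|M\|_F\le\|B\|\|B\|_F\le4/\sqrt m$. Fact (F5) now gives
\[
|\mathcal E(v,v)|\le C_1(4\tau+16\tau^2)
\]
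outside an event of total probability at most $e^{-m}+2e^{-k}$.

Substituting these bounds into \eqref{eq:split} shows that $|\|\Phi x\|_2^2-1|=\cO(\tau)$, which is at most $\epsilon$ for large $C$. The overall failure probability is at most $3p/10+3e^{-k}\le p$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} N. Ailon and B. Chazelle. The fast Johnson-Lindenstrauss transform and approximate nearest neighbors. {\it SIAM J. Comput.} 39, 2009.
\bibitem{AL09} N. Ailon and E. Liberty. Fast dimension reduction using Rademacher series on dual BCH codes. {\it Discrete Comput. Geom.} 42, 2009.
\bibitem{AL13} N. Ailon and E. Liberty. An almost optimal unrestricted fast Johnson-Lindenstrauss transform. {\it ACM Trans. Algorithms} 9, 2013.
\bibitem{AR} N. Ailon and H. Rauhut. Fast and RIP-optimal transforms. {\it Discrete Comput. Geom.} 52, 2014.
\bibitem{ARao} J. Alman and K. Rao. Faster Walsh-Hadamard and discrete Fourier transforms from matrix non-rigidity. {\it STOC}, 2023.
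\bibitem{AW} J. Alman and R. Williams. Probabilistic rank and matrix rigidity. {\it STOC}, 2017.
\bibitem{BK} S. Bamberger and F. Krahmer. Optimal fast Johnson-Lindenstrauss embeddings for large data sets. {\it Sampl. Theory Signal Process. Data Anal.} 19, 2021.
\bibitem{Chi} R. Chiclana. Randomly permuted orthogonal products and fast dimension reduction. arXiv:2608.18557, 2026.
\bibitem{FW} Y. Feng and D. Woodruff. Fast approximate $\ell_p$ Chamfer distance via lopsided embeddings and structured JL. arXiv:2611.11151, 2026.
\bibitem{FR} S. Foucart and H. Rauhut. {\it A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.
\bibitem{GN} D. Gross and V. Nesme. Note on sampling without replacing from a finite collection of matrices. arXiv:1001.2738, 2010.
\bibitem{Hoe} W. Hoeffding. Probability inequalities for sums of bounded random variables. {\it J. Amer. Statist. Assoc.} 58, 1963.
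\bibitem{HA} K.-H. Huang and J. Abraham. Algorithm-based fault tolerance for matrix operations. {\it IEEE Trans. Comput.} 33, 1984.
\bibitem{IST} M. Iwen, B. Schmidt, and A. Tavakoli. On fast Johnson-Lindenstrauss embeddings of compact submanifolds of $\R^N$ with boundary. arXiv:2110.04193, 2021.
\bibitem{JPSSS} V. Jain, N. Pillai, A. Sah, M. Sawhney, and A. Smith. Fast and memory-optimal dimension reduction using Kac's walk. {\it Ann. Appl. Probab.} 32, 2022.
\bibitem{JW} T. S. Jayram and D. Woodruff. Optimal bounds for Johnson-Lindenstrauss transforms and streaming problems with subconstant error. {\it ACM Trans. Algorithms} 9, 2013.
\bibitem{JP} K. Joag-Dev and F. Proschan. Negative association of random variables with applications. {\it Ann. Statist.} 11, 1983.
\bibitem{JL} W. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\it Contemp. Math.} 26, 1984.
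\bibitem{KMN} D. Kane, R. Meka, and J. Nelson. Almost optimal explicit Johnson-Lindenstrauss families. {\it RANDOM}, 2011.
\bibitem{KN} D. Kane and J. Nelson. Sparser Johnson-Lindenstrauss transforms. {\it J. ACM} 61, 2014.
\bibitem{KW} F. Krahmer and R. Ward. New and improved Johnson-Lindenstrauss embeddings via the restricted isometry property. {\it SIAM J. Math. Anal.} 43, 2011.
\bibitem{Lee} K. Lee, M. Lam, R. Pedarsani, D. Papailiopoulos, and K. Ramchandran. Speeding up distributed machine learning using codes. {\it IEEE Trans. Inform. Theory} 64, 2018.
\bibitem{LAS} E. Liberty, N. Ailon, and A. Singer. Dense fast random projections and lean Walsh transforms. {\it Discrete Comput. Geom.} 45, 2011.
\bibitem{LZ} E. Liberty and S. Zucker. The mailman algorithm: a note on matrix-vector multiplication. {\it Inform. Process. Lett.} 109, 2009.
\bibitem{OAI} OpenAI. Preprint on a power saving for the exact discrete Fourier transform, 2026. Cited from memory, for context only.
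\bibitem{RV08} M. Rudelson and R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. {\it Comm. Pure Appl. Math.} 61, 2008.
\bibitem{RV13} M. Rudelson and R. Vershynin. Hanson-Wright inequality and sub-gaussian concentration. {\it Electron. Commun. Probab.} 18, 2013.
\bibitem{Spi} D. Spielman. Linear-time encodable and decodable error-correcting codes. {\it IEEE Trans. Inform. Theory} 42, 1996.
\end{thebibliography}

\end{document}
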